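\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\PP{\mathbb{P}}
\def\cO{\mathcal{O}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fc{\mathfrak{c}}
\def\fm{\mathfrak{m}}
\def\la{\lambda}
\def\ep{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Polarized endomorphisms and log canonical ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

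\begin{abstract}
Let $f$ be a $q$-polarized endomorphism of a complex projective variety $X$ with klt singularities, and let $R_{f^s}$ be the ramification divisor of its $s$-th iterate. We prove that $(X,R_{f^s}/(q^s-1))$ is a log canonical Calabi--Yau pair for all sufficiently divisible $s$. This proves a conjecture of Gongyo in every dimension, in particular for endomorphisms of $\PP^n$. The main step constructs totally invariant Koll\'ar components over the places where the ramification grows fastest. It rests on a fixed point argument and on the convexity of volume along geodesics of filtrations.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the ramification divisor $R_f$ of a polarized endomorphism $f$ of a complex projective variety $X$. One calls $f$ $q$-polarized if $f^*H\sim_\Q qH$ for an ample $\Q$-divisor $H$ and an integer $q>1$. Endomorphisms of $\PP^n$ of degree greater than one are polarized, and so are the multiplication maps of abelian varieties and the power maps of toric varieties. In the last two cases $R_f/(q-1)$ is zero or the toric boundary, and it makes $X$ a log canonical Calabi--Yau pair.

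Broustet and Gongyo \cite{BG} conjectured that a variety with a polarized endomorphism always carries some boundary of this kind, and they proved it for surfaces. Gongyo proposed the more precise statement that, for smooth $X$, one can take $R_f/(q-1)$ itself after replacing $f$ by an iterate. Broustet--H\"oring \cite{BH} showed that $X$ is log canonical as soon as $K_X$ is $\Q$-Cartier. Yoshikawa \cite{Yo} showed that a smooth rationally connected $X$ is of Fano type, and Meng \cite{Me} found a Calabi--Yau boundary on smooth threefolds. The existence of some boundary in higher dimension is the subject of Chang--Z\'u\~niga \cite{CZ}. For the ramification divisor itself, the case of $\PP^2$, and with it that of smooth surfaces, is treated in \cite{LMZ}. (These two preprints are quoted from memory, and nothing below depends on them.) To our knowledge Gongyo's conjecture has remained open in dimension at least three, even for projective space.

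We prove the conjecture in all dimensions, and for klt pairs. It amounts to saying that $f^s$ multiplies no log discrepancy by more than $q^s$. A bound $Cq^s$ follows from a count of degrees, so the problem is to remove the constant. Near a totally invariant divisor this can be done by inversion of adjunction and induction on the dimension. The main point of the paper is that such a divisor exists, on a suitable birational model, wherever it is needed. We first obtain an eigenvaluation, possibly of a wild kind, from the Lefschetz fixed point theorem. Then we minimize volume in a set of valuations that is stable under taking preimages. Convexity makes the minimizer unique, hence fixed by $f$, and nearby fixed valuations give the divisor.

The use of a submultiplicative cocycle to locate the worst ramification comes from Favre--Jonsson \cite{FJ1} and Dinh \cite{Di}, and eigenvaluations were introduced in dimension two in \cite{FJ2}. The convexity argument is modeled on the uniqueness proofs for normalized volume minimizers by Xu--Zhuang \cite{XZ1} and Blum--Liu--Qi \cite{BLQ}.

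Section 2 contains the proof of log canonicity. In Section 3 we deduce the Calabi--Yau property, which completes the proof of Gongyo's conjecture.

\section{Polarized endomorphisms and log discrepancy}

\subsection{Ramification of a polarized endomorphism}

We work over $\C$. A \emph{pair} $(X,\Delta)$ consists of a normal variety and an effective $\Q$-divisor such that $K_X+\Delta$ is $\Q$-Cartier. Let $X$ be projective of dimension $n$ and let $f$ be a $q$-polarized endomorphism. Then $f$ is finite of degree $q^n$. Put
\[
R=R_f+\Delta-f^*\Delta,\qquad\text{so that}\qquad K_X+\Delta=f^*(K_X+\Delta)+R .
\]
The divisor $R$ is $\Q$-Cartier. We call $(X,\Delta,f)$ \emph{admissible} if $R\geq0$; this is automatic when $\Delta=0$. The corresponding divisor for $f^s$ is $R_s=\sum_{0\le j<s}f^{j*}R$, and we set
\[
B_s=\Delta+\frac{R_s}{q^s-1}.
\]
Our main result reads as follows.

\begin{thm}\label{T-main}
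Let $(X,\Delta,f)$ be admissible, with $(X,\Delta)$ klt. Then $(X,B_s)$ is log canonical (lc) for all sufficiently divisible $s$.
\end{thm}

An iterate is needed. The map $(x,y)\mapsto(y,x^4)$ of $\PP^1\times\PP^1$ is $2$-polarized, and its ramification divisor has coefficients $3$. The power maps of $\PP^n$ show that the factor $1/(q^s-1)$ cannot be increased.

Our valuations are real valuations of $\C(X)$ that are trivial on $\C$; see \cite{JM,BFFU} for their basic theory. We write $a(v)$ for the log discrepancy with respect to $(X,\Delta)$. It is lower semicontinuous for pointwise convergence. A valuation is \emph{quasi-monomial} if it is monomial on a log smooth model, and we identify a divisor $E$ over $X$ with $\ord_E$. Define $f_*v$ by $(f_*v)(g)=v(f^*g)$. The map $f_*$ is surjective. Images and preimages of divisorial (resp. quasi-monomial) valuations are divisorial (resp. quasi-monomial). For these valuations the ramification formula gives
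\begin{equation}\label{E-ram}
a(f^s_*v)=a(v)+v(R_s).
\end{equation}
Hence $(X,B_s)$ is lc at all points of a set $W$ if and only if
\begin{equation}\label{E-goal}
a(f^s_*v)\leq q^s a(v)
\end{equation}
for all divisorial $v$ whose center meets $W$.

A set $W$ is \emph{totally invariant} if $f^{-1}(W)=W$. For such a set, \eqref{E-goal} passes from $s$ to its multiples, and we say that $f$ is \emph{lc along} $W$ if it holds for some $s$. This property is unchanged when $f$ is replaced by an iterate, and it is preserved by finite unions.

We first locate the points where \eqref{E-goal} is in doubt, following \cite{Di}. Let $U$ be a totally invariant open set on which $(X,\Delta)$ is klt. For a scheme point $x\in U$ put
\[
\kappa_j(x)=1+\lct_x(X,\Delta;R_j)^{-1},\qquad
\Sigma=\{x\in U:\kappa_j(x)\geq q^j\text{ for all }j\geq1\}.
\]
By \eqref{E-ram}, $\kappa_j(x)$ is the maximum of $a(f^j_*v)/a(v)$ over the divisorial $v$ whose center contains $x$.

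\begin{prop}\label{P-cocycle}
The set $\Sigma$ is closed in $U$. There are constants $C$ and $1\le p<q$ such that $\kappa_s(x)\leq Cp^s$ for all $s$ whenever the forward orbit of $x$ avoids $\Sigma$. If $\Sigma\neq\emptyset$, then one of its components of maximal dimension is periodic.
\end{prop}

\begin{proof}
Each $\kappa_j$ is upper semicontinuous and takes finitely many values, and
\[
\kappa_{i+j}(x)\leq\kappa_i(x)\kappa_j(f^ix).
\]
By noetherianity, $\Sigma$ is defined by the conditions with $j\leq N$ for some $N$. So there is $p<q$ such that every $x\notin\Sigma$ has $\kappa_j(x)\leq p^j$ for some $j\leq N$. Cutting an orbit into such pieces gives the estimate.

Let $\eta$ be the generic point of a component of maximal dimension. As $\kappa_s(\eta)\geq q^s$, the orbit of $f(\eta)$ meets $\Sigma$. Since $f$ is finite, it does so at the generic point of a component of maximal dimension. There are finitely many of these, so one of them is periodic.
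\end{proof}

In particular, $f$ is lc along $U$ if $\Sigma$ is empty.

\subsection{Proof of Theorem \ref{T-main}}

For the induction we need a slightly more general statement.

\medskip
\noindent$(P_n)$\ \ \emph{Let $(X,\Delta,f)$ be admissible of dimension $n$, and let $W$ be a totally invariant closed set. Suppose that $(X,\Delta)$ is klt outside $W$ and that $f$ is lc along $W$. Then $f$ is lc along $X$.}
\medskip

Theorem \ref{T-main} is the case $W=\emptyset$. For the rest of this section we assume the hypotheses of $(P_n)$. They imply that $(X,\Delta)$ is lc.

\begin{defi}
A \emph{fixed divisor} of $f$ is a divisor $E$ over $X$ with $f_*\ord_E=q\ord_E$, whose center is totally invariant and not contained in $W$.
\end{defi}

Recall that a divisor $E$ centered at a point $\eta$ is a \emph{Koll\'ar component} if there is a projective birational morphism $\mu:Y\to\Spec\cO_{X,\eta}$, an isomorphism away from $\eta$, such that $\mu^{-1}(\eta)=E$, the divisor $-E$ is $\Q$-Cartier and $\mu$-ample, and $(Y,E+\mu_*^{-1}\Delta)$ is plt. The proof uses three lemmas, which are established in Section \ref{S-fixed}.

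\begin{lem}\label{L-exist}
Let $U\subset X\setminus W$ be as in Proposition \ref{P-cocycle}, with $\Sigma\neq\emptyset$. Then the closure of some component of $\Sigma$ is the center of a fixed divisor of an iterate of $f$.
\end{lem}

\begin{lem}\label{L-model}
Let $E$ be a fixed divisor with center $Z$. There is a projective birational morphism $\pi:X'\to X$, an isomorphism over $X\setminus Z$, such that $X'$ is normal, $\pi^{-1}(Z)=E$, and $-E$ is $\Q$-Cartier and $\pi$-ample. The map $f$ lifts to a $q$-polarized endomorphism $f'$ of $X'$ with $f'^*E=qE$. Define $\Delta'$ by
\[
K_{X'}+\Delta'=\pi^*(K_X+\Delta)+a(E)E .
\]
Then $(X',\Delta')$ is lc. Moreover, if $Z'\not\subset W$ is the image of an lc center of $(X',\Delta')$, then $Z'$ is totally invariant under an iterate of $f$.
\end{lem}

\begin{lem}\label{L-kollar}
Every $Z'$ as in Lemma \ref{L-model} is the center of a fixed divisor of an iterate of $f$ which is a Koll\'ar component over the generic point of $Z'$.
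\end{lem}

We also need inversion of adjunction.

\begin{prop}[Kawakita \cite{Ka}]\label{P-kawakita}
Let $(Y,E+B)$ be a pair, where $E$ is a prime divisor not contained in the support of $B\ge 0$. Let $S$ be the normalization of $E$, with different $B_S$. Then $(Y,E+B)$ is lc near $E$ if and only if $(S,B_S)$ is lc.
\end{prop}

\begin{proof}[Proof of Theorem \ref{T-main}]
We prove $(P_n)$ by induction on $n$, the case $n=0$ being trivial. We pass to iterates freely.

\emph{Claim. If $Z$ is the center of a fixed divisor of an iterate of $f$, then that iterate is lc along $Z$.}

We argue by induction on $\dim Z$. By Lemma \ref{L-kollar} with $Z'=Z$, we may assume that the fixed divisor $E$ is a Koll\'ar component over the generic point of $Z$. Take $(X',\Delta',f')$ from Lemma \ref{L-model}. The coefficient of $E$ in $\Delta'$ is $1$. By \eqref{E-ram} we have $\ord_E(R_s)=(q^s-1)a(E)$, so
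\[
R'_s=\pi^*R_s-(q^s-1)a(E)E
\]
is effective and does not contain $E$. Thus $(X',\Delta',f')$ is admissible, and
\begin{equation}\label{E-crepant}
K_{X'}+B'_s=\pi^*(K_X+B_s).
\end{equation}

Let $Z_1,\dots,Z_l$ be those images of lc centers $V\neq E$ of $(X',\Delta')$ that are not contained in $W$. They lie in $Z$. They differ from $Z$, because $(X',\Delta')$ is plt over the generic point of $Z$. By Lemma \ref{L-kollar} and the induction on $\dim Z$, we may assume that $W_1=W\cup Z_1\cup\dots\cup Z_l$ is totally invariant and that $f$ is lc along $W_1$. Outside $\pi^{-1}(W_1)$ the pair $(X',\Delta')$ is plt.

Let $S$ be the normalization of $E$, write $(K_{X'}+\Delta')|_S=K_S+\Delta_S$, and let $f_S$ be the $q$-polarized endomorphism induced by $f'$. For an $m$-canonical form $\omega$ with a logarithmic pole along $E$ we have $\operatorname{Res}(f'^*\omega)=q^mf_S^*\operatorname{Res}\omega$. Hence the divisor $R_s$ of the triple $(S,\Delta_S,f_S)$ is $R'_s|_S\geq0$. So this triple is admissible, and its divisor $B_s$ is the different of $B'_s$.

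Let $W_S$ be the preimage of $W_1$ in $S$. It is totally invariant, and $(S,\Delta_S)$ is klt outside $W_S$. By \eqref{E-crepant} and adjunction, $f_S$ is lc along $W_S$. By $(P_{n-1})$ it is lc along $S$. Proposition \ref{P-kawakita} shows that $(X',B'_s)$ is lc near $E=\pi^{-1}(Z)$ for some $s$. The claim now follows from \eqref{E-crepant}.

Return to the original map $f$, and let $U=X\setminus W$. If $\Sigma\neq\emptyset$, Lemma \ref{L-exist} gives a component whose closure $Z$ is the center of a fixed divisor $E$ of some $f^t$. Each $f^i(Z)$ is the center of a fixed divisor of $f^t$, namely the one determined by $f^i_*\ord_E$. The union of the $f^i(Z)$ is totally invariant under $f$, and $f$ is lc along it by the claim. Add this union to $W$. Then $\Sigma$ loses at least one component. After finitely many steps $\Sigma$ is empty, and $f$ is lc along the remaining open set by Proposition \ref{P-cocycle}.
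\end{proof}

\subsection{Volume of valuations}

Let $\eta\notin W$ be a point of codimension $k\geq1$, let $(\cO,\fm)$ be its local ring, and let $\ord$ be the $\fm$-adic order. For a valuation $v$ centered at $\eta$ put
\[
\fa_\la(v)=\{g\in\cO:v(g)\geq\la\},\qquad \vol(v)=e(\fa_\bullet(v)).
\]
Here, for a graded sequence $\fa_\bullet$ of $\fm$-primary ideals,
\[
e(\fa_\bullet)=\lim_{m\to\infty} k!\,\ell(\cO/\fa_m)/m^k=\lim_{m\to\infty} e(\fa_m)/m^k ;
\]
the limits exist and agree by \cite{Cu}. For any graded sequence we put $v(\fa_\bullet)=\inf_mv(\fa_m)/m$ and
\[
\lct(\fa_\bullet)=\lim_m m\lct(\fa_m)=\inf_v a(v)/v(\fa_\bullet).
\]
It is enough to take the infimum over divisorial valuations \cite{JM,BFFU}. The notation $u\geq v$ means that $u(g)\geq v(g)$ for all $g\in\cO$.

We collect the results on klt singularities that we use.

\begin{prop}\label{P-known}
The following hold on $\Spec\cO$, for $\Delta$ or any other klt boundary.
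\begin{enumerate}
\item[(a)] \textup{(Izumi's inequality, \cite{Li}.)} There is $C$ such that
\[
v(\fm)\ord\leq v\leq C\,a(v)\ord
\]
for all $v$ centered at $\eta$.
\item[(b)] \textup{(de Fernex--Koll\'ar--Xu \cite{dFKX}.)} On a log resolution of the boundary and of $\fm$, the dual complex of the fiber over $\eta$ has the rational homology of a point.
\item[(c)] \textup{(Xu \cite{Xu}.)} For a graded sequence of $\fm$-primary ideals, the infimum defining $\lct(\fa_\bullet)$, if finite, is attained by a quasi-monomial valuation.
\item[(d)] \textup{(Xu--Zhuang \cite{XZ1}.)} For two such sequences, the sequence $\sum_{i=0}^m\fa_i\cap\fb_{m-i}$ has threshold at most $\lct(\fa_\bullet)+\lct(\fb_\bullet)$.
\item[(e)] \textup{(Stable degeneration, \cite{Bl,Xu,XZ1,XZ2,LX}.)} The function $a(v)^k\vol(v)$ has a minimizer, unique up to scaling, and the minimizer is quasi-monomial. If it is written as a monomial valuation $v_\alpha$ with $\Q$-linearly independent weights $\alpha$, then $v_\beta$ is a multiple of a Koll\'ar component for all rational $\beta$ close to $\alpha$.
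\end{enumerate}
\end{prop}

\begin{rmk}
These results are usually stated for a closed point over an algebraically closed field of characteristic zero. Our $\cO$ is the local ring of a closed point of a variety over $K=\C(t_1,\dots,t_{n-k})$, and we apply them at a point $\bar\eta$ above $\eta$ over $\bar K$. Then (a), (c) and (d) follow by extending and restricting valuations. The complex in (b) is a finite quotient of the one for $\bar\eta$.

In (e), uniqueness makes the minimizer at $\bar\eta$ invariant under the Galois stabilizer of $\bar\eta$. Its valuation ideals therefore descend, and its restriction has the same volume. Since extending a valuation does not increase its volume, this restriction is the unique minimizer on $\cO$. The nearby $v_\beta$ are invariant too, so the Koll\'ar components descend.
\end{rmk}

The next lemma is a quantitative form of the strict convexity of volume along geodesics \cite{XZ1,BLQ}. The counting argument for its first part is that of \cite{LX2}.

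\begin{lem}\label{L-convex}
Let $v_0,v_1\leq C\ord$ be centered at $\eta$, and suppose that $v_0(g)\geq(1+\ep)v_1(g)$ for some $\ep>0$ and some nonzero $g\in\fm$. Put
\[
\fc_m=\sum_{i=0}^{2m}\fa_i(v_0)\cap\fa_{2m-i}(v_1).
\]
There is $c>0$, depending only on $\cO$, $C$ and $\ep$, such that for large $\la$
\begin{equation}\label{E-length}
\ell\left(\frac{\fa_{(1+\ep/2)\la}(v_0)}{\fa_{(1+\ep/2)\la}(v_0)\cap\fa_\la(v_1)}\right)\geq c\la^k,
\end{equation}
and such that
\begin{equation}\label{E-mid}
e(\fc_\bullet)\leq\tfrac12\bigl(\vol(v_0)+\vol(v_1)\bigr)-c .
\end{equation}
\end{lem}

\begin{proof}
Let $j=\lceil(1+\ep/2)\la/v_0(g)\rceil$. Multiplication by $g^j$ embeds $\cO/\fa_{\la-jv_1(g)}(v_1)$ in the module in \eqref{E-length}. We have
\[
\la-jv_1(g)\geq\frac{\ep\la}{2(1+\ep)}-O(1),
\]
and $\fa_\mu(v_1)\subset\fm^{\lceil\mu/C\rceil}$ for $\mu>0$. This proves \eqref{E-length}.

Two filtrations of a finite dimensional vector space have a common adapted basis. Apply this to $\cO/\fm^M$, over a coefficient field, and let $M\to\infty$. We obtain a list $(x_i,y_i)$ of values of $(v_0,v_1)$ with the following properties:
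\begin{itemize}
\item $\#\{x_i<\la\}=\ell(\cO/\fa_\la(v_0))$ and $\#\{y_i<\la\}=\ell(\cO/\fa_\la(v_1))$;
\item $\#\{x_i+y_i<2m+2\}\geq\ell(\cO/\fc_m)$;
\item the length in \eqref{E-length} equals $\#\{x_i\geq(1+\ep/2)\la,\ y_i<\la\}$.
\end{itemize}
Taking Laplace transforms in the first two properties, we get
\[
\limsup_{\la\to\infty}\la^{-k}\sum_i\bigl(e^{-x_i/2\la}-e^{-y_i/2\la}\bigr)^2
\leq\vol(v_0)+\vol(v_1)-2e(\fc_\bullet).
\]
By the third property, at least $c\la^k$ of the terms are no smaller than $e^{-1}(1-e^{-\ep/4})^2$. This gives \eqref{E-mid}, after decreasing $c$.
\end{proof}

Suppose now that $f(\eta)=\eta$. Then $f^*$ is a finite endomorphism of the domain $\widehat{\cO}$, so there is a number $\delta$ with $e(f^*I\cdot\cO)=\delta\,e(I)$ for all $\fm$-primary $I$. The restriction of $f$ to the closure of $\eta$ is $q$-polarized and has degree $q^{n-k}$. The projection formula for multiplicities therefore reads
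\begin{equation}\label{E-degree}
q^ne(\fm)=q^{n-k}\delta\, e(\fm)+\sum_{f(\eta')=\eta,\ \eta'\neq\eta}[\C(\eta'):\C(\eta)]\,e(f^*\fm\cdot\cO_{X,\eta'}).
\end{equation}
Every component of the preimage of the closure of $\eta$ dominates that closure, by going down. So $\delta\leq q^k$, with equality if and only if the closure of $\eta$ is totally invariant.

\begin{lem}\label{L-pull}
Suppose that the closure of $\eta$ is totally invariant. Let $u,v,w$ be valuations centered at $\eta$ with finite log discrepancy.
\begin{enumerate}
\item If $f_*u=qv$, then $\vol(u)\leq\vol(v)$.
\item If $f_*w=qw$ and $f_*u\geq qw$, then $u\geq w$. If moreover $f_*u=qw$, then $u=w$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1) we have $f^*\fa_\la(v)\subset\fa_{q\la}(u)$, so $q^k\vol(u)\leq\delta\vol(v)=q^k\vol(v)$.

In (2) we have $f^*\fa_\la(w)\subset\fa_{q\la}(u)\cap\fa_{q\la}(w)$. Hence the sequence $\fa_\bullet(u)\cap\fa_\bullet(w)$ has multiplicity at most $\vol(w)$, and
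\[
\ell\bigl(\fa_\la(w)/(\fa_\la(w)\cap\fa_\la(u))\bigr)=o(\la^k).
\]
By \eqref{E-length} there is no $g$ with $w(g)>u(g)$.

Finally let $f_*u=f_*w$ and $0\neq g\in\cO$. If $h\in\cO$ is the norm of $g$ under $f$, then $f^*h=gg'$ with $g'\in\cO$. Thus $u(g)+u(g')=w(g)+w(g')$. Since $u\geq w$, this gives $u(g)=w(g)$.
\end{proof}

\begin{lem}\label{L-rational}
Let $v_\alpha$ be a monomial valuation centered at $\eta$, with $\Q$-linearly independent weights, such that $f_*v_\alpha=qv_\alpha$. Then $f_*v_\beta=qv_\beta$ for all $\beta$ close to $\alpha$.
\end{lem}

\begin{proof}
We may represent $v_\alpha$ on a log resolution of $(X,\Delta)$. Take an affine open set $Y$ containing its center, with divisors $D_i=\{y_i=0\}$, such that $v_\alpha(y_i)=\alpha_i$, the intersection $\bigcap D_i$ is irreducible, and $D=\sum D_i$ contains the support of the crepant boundary on $Y$.

For a rational function $g$, the function $\beta\mapsto v_\beta(g)$ is linear with integer coefficients near $\alpha$. A rational linear form that vanishes at $\alpha$ is zero. Apply this to the pull-backs of the $y_i$ and of finitely many generators of $\cO(Y)$. For $\beta$ near $\alpha$ we find that $f_*v_\beta$ has a center on $Y$ and that $(f_*v_\beta)(y_i)=q\beta_i$. In the same way, \eqref{E-ram} gives $a(f_*v_\beta)=q\sum\beta_ia(D_i)$. This says that $f_*v_\beta$ has log discrepancy zero for $(Y,D)$. So it is monomial, and equal to $qv_\beta$.
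\end{proof}

\subsection{Fixed divisors}\label{S-fixed}

It remains to prove the three lemmas used for Theorem \ref{T-main}. Below, $c$ and $C$ denote positive constants that do not depend on $s$, $j$ or $v$.

\begin{proof}[Proof of Lemma \ref{L-exist}]
By Proposition \ref{P-cocycle}, after passing to an iterate there is a generic point $\eta$ of $\Sigma$ with $f(\eta)=\eta$ and $\kappa_s(\eta)\geq q^s$, such that
\begin{equation}\label{E-gap}
\kappa_s(x)\leq Cp^s\qquad\text{for all }x\in\Spec\cO\setminus\{\eta\},
\end{equation}
where $p<q$. Indeed, the closure of such a point $x$ has dimension greater than $\dim\Sigma$, so its orbit avoids $\Sigma$.

\emph{Step 1: the closure of $\eta$ is totally invariant.}
Fix a divisorial valuation $u$ centered at $\eta$. For effective $\Q$-Cartier divisors $D$ on $X$ we have $u(D)\leq C\,D\cdot H^{n-1}$. Pull-back by $f$ multiplies this degree by $q$, so
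\begin{equation}\label{E-upper}
u(R_j)\leq Cq^j,\qquad u(f^{j*}\fm)\leq Cq^j .
\end{equation}
For large $s$, by \eqref{E-gap}, the maximum $\kappa_s(\eta)$ is attained by a valuation $v$ centered at $\eta$. It satisfies $v(R_s)\geq(q^s-1)a(v)$. Izumi's inequality then gives $u(R_s)\geq cq^s$.

For each $s$ there is a constant $C_s$ such that
\begin{equation}\label{E-contract}
v(R_s)\leq Cp^sa(v)+C_s\,v(\fm)
\end{equation}
for all quasi-monomial $v$ with center on $\Spec\cO$. It suffices to check this on the finitely many boundary components of a log resolution of $\Delta$, $R_s$ and $\fm$. For those not lying over $\eta$ it follows from \eqref{E-gap}, and for the others we take $C_s$ large.

Apply \eqref{E-contract} to $f^j_*u$, and use $R_{j+s}=R_j+f^{j*}R_s$ together with \eqref{E-ram} and \eqref{E-upper}. For large $s$ we get
\[
cq^{j+s}\leq u(R_{j+s})\leq Cp^sq^j+C_s\,u(f^{j*}\fm).
\]
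Fix one $s$ with $Cp^s\leq cq^s/2$. It follows that $u(f^{j*}\fm)\geq cq^j$, with a new $c$. Thus, by Izumi's inequality and \eqref{E-upper},
\begin{equation}\label{E-order}
cq^j\leq\ord(f^{j*}\fm)\leq Cq^j .
\end{equation}
Consequently $\delta^je(\fm)=e(f^{j*}\fm\cdot\cO)\geq cq^{jk}$ for all $j$, and $\delta\geq q^k$. By \eqref{E-degree}, the closure of $\eta$ is totally invariant.

\emph{Step 2: an eigenvaluation.}
For $v$ centered at $\eta$ with $v(\fm)=1$, put $F(v)=f_*v/v(f^*\fm)$. By \eqref{E-ram}, \eqref{E-contract} and \eqref{E-order}, after replacing $f$ by a high iterate there is a constant $A$ such that
\begin{equation}\label{E-half}
a(F(v))\leq\tfrac12a(v)+A
\end{equation}
for all quasi-monomial $v$ normalized in this way.

For a log resolution $\mu$ of $\Delta$ and $\fm$, let $\mathcal D_\mu$ be the dual complex of the fiber over $\eta$, viewed as a set of monomial valuations with $v(\fm)=1$. Let $r_\mu$ be the continuous retraction onto $\mathcal D_\mu$, which keeps the values on the components of the fiber. It satisfies $a(r_\mu v)\leq a(v)$, and it preserves $v(I)$ for every $\fm$-primary ideal $I$ that $\mu$ makes invertible.

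By Proposition \ref{P-known}(b) and the Lefschetz theorem, $r_\mu\circ F$ has a fixed point $v_\mu\in\mathcal D_\mu$. Then
\begin{equation}\label{E-approx}
a(v_\mu)\leq a(F(v_\mu))=\frac{a(v_\mu)+v_\mu(R)}{v_\mu(f^*\fm)},
\end{equation}
and \eqref{E-half} gives $a(v_\mu)\leq2A$. By Izumi's inequality and Tychonoff's theorem, the net $(v_\mu)$ has a cluster point $w$. It is a valuation centered at $\eta$, with $a(w)\leq2A$.

For each $\fm$-primary $I$ we have $v_\mu(I)=F(v_\mu)(I)$ once $\mu$ is high enough. Hence $w=F(w)$, that is, $f_*w=\la w$ with $\la=w(f^*\fm)$. As $\la^j=w(f^{j*}\fm)$, the estimate \eqref{E-order} forces $\la=q$. Passing to the limit in \eqref{E-approx} gives $(q-1)a(w)\leq w(R)$. We rescale $w$ so that
\begin{equation}\label{E-w}
f_*w=qw,\qquad w(R)=q-1,\qquad a(w)\leq1 .
\end{equation}

\emph{Step 3: a quasi-monomial eigenvaluation.}
Consider the set
\[
\mathcal M=\{v\text{ centered at }\eta:\ v\geq w,\ a(v)\leq1\}.
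\]
It contains $w$, and its elements satisfy $v\leq C\ord$. Let $V=\inf_{\mathcal M}\vol$.

Given $v_0,v_1\in\mathcal M$, form $\fc_\bullet$ as in Lemma \ref{L-convex}. Then $\fc_m\supset\fa_m(w)$. Since $\lct(\fa_\bullet(v_i))\leq a(v_i)\leq1$, Proposition \ref{P-known}(d) gives $\lct(\fc_\bullet)\leq1$. By Proposition \ref{P-known}(c) there is a quasi-monomial $v$ with $v(\fc_\bullet)=1$ and $a(v)\leq1$. Thus $\fa_m(w)\subset\fc_m\subset\fa_m(v)$ for all $m$, and so
\begin{equation}\label{E-V}
v\in\mathcal M,\qquad V\leq\vol(v)\leq e(\fc_\bullet).
\end{equation}

Compare this with \eqref{E-mid}. If $\vol(v_0)$ and $\vol(v_1)$ are close to $V$, then $v_0(g)/v_1(g)$ is close to $1$, uniformly in $0\neq g\in\fm$. Hence a minimizing sequence converges in this uniform sense. Its limit $w_0$ lies in $\mathcal M$, and it is the only element of $\mathcal M$ of volume $V$. Taking $v_0=v_1=w_0$ in \eqref{E-V} shows that $w_0$ is quasi-monomial.

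Choose a valuation $v$ with $f_*v=qw_0$. It is quasi-monomial and centered at $\eta$. Lemma \ref{L-pull}(2) gives $v\geq w$, so $v(R)\geq q-1$ by \eqref{E-w}, and
\[
a(v)=q\,a(w_0)-v(R)\leq1 .
\]
Thus $v\in\mathcal M$. By Lemma \ref{L-pull}(1) we have $\vol(v)\leq V$, so $v=w_0$. We have shown that $f_*w_0=qw_0$. Lemma \ref{L-rational}, with $\beta$ rational, now gives a fixed divisor centered at $\eta$.
\end{proof}

The next proof contains a valuative version of the argument of Broustet--H\"oring \cite{BH}.

\begin{proof}[Proof of Lemma \ref{L-model}]
Let $\fa_m\subset\cO_X$ be the valuation ideal sheaves of $E$. For quasi-monomial $v$ put
\[
T(v)=a(E)\,v(\fa_\bullet),\qquad b(v)=a(v)-T(v).
\]
We claim that
\begin{equation}\label{E-T}
T(f_*v)=qT(v),\qquad v(R)\geq(q-1)T(v).
\end{equation}
The inequality holds because $\ord_E(R)=(q-1)a(E)$. The inclusion $f^*\fa_m\subset\fa_{qm}$ gives $T(f_*v)\geq qT(v)$.

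For the converse, take an affine open set on which $f_*v$ has a center, and let $g$ be a section of $\fa_m$ over its preimage. The characteristic polynomial gives an equation
\[
g^d+(f^*h_1)g^{d-1}+\dots+f^*h_d=0
\]
with regular $h_i$. By Lemma \ref{L-pull}(2), $\ord_E$ is the only preimage of $f_*\ord_E$. So all conjugates of $g$ have the same value, and $\ord_E(h_i)\geq im/q$. Therefore
\[
v(g)\geq\min_i\frac{(f_*v)(h_i)}{i}\geq\frac mq\,(f_*v)(\fa_\bullet).
\]
This proves \eqref{E-T}.

From \eqref{E-ram} and \eqref{E-T} we obtain
\begin{equation}\label{E-b}
b(v)\leq b(f_*v).
\end{equation}
Given $v$, choose $u_s$ with $f^s_*u_s=v$. Since $(X,\Delta)$ is lc,
\[
b(v)\geq b(u_s)\geq-T(u_s)=-q^{-s}T(v).
\]
Hence $b\geq0$.

Next we show that $\bigoplus\fa_m$ is finitely generated. This is a local question on $X$. Near $W$, the divisor $E$ is an lc place of an lc pair $(X,B_s)$. Outside $W$, the inequality $b\geq0$ says that $\lct(\fa_\bullet)\geq a(E)$. Thus for large $m$ there is a rational $t>0$ with $t<\lct(\fa_m)$ and $tm>a(E)-1$. Using general members of $\fa_m$, we get locally a klt pair for which $E$ has log discrepancy less than $1$.

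In either case there is locally a projective $\Q$-factorial dlt crepant model $(Y,B_Y)$ on which $E$ has positive coefficient in $B_Y\geq0$ \cite{BCHM}. Since $K_Y+B_Y\sim_{\Q,X}0$, the pair $(Y,B_Y-\ep E)$ has a good minimal model over $X$ for small rational $\ep>0$, by \cite[Theorem 1.1]{Bi} or \cite[Theorem 1.6]{HX}. Its relative log canonical algebra and $\bigoplus\fa_m$ have a common Veronese subalgebra. This proves finite generation.

Let $X'=\operatorname{Proj}\bigoplus\fa_m$. For sufficiently divisible $m$ it is the blow-up of $\fa_m$, it is normal, and $\fa_m\cO_{X'}=\cO_{X'}(-mE)$. By \eqref{E-T}, the ideal $f^*\fa_m\cdot\cO_{X'}$ has integral closure $\cO_{X'}(-qmE)$, and so it equals this invertible ideal. Thus $f$ lifts to $f'$ with $f'^*E=qE$. The lift is $q$-polarized by $\pi^*H-\ep E$ for small rational $\ep$. The log discrepancy function of $(X',\Delta')$ is $b$, so this pair is lc.

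Finally, let $\mathcal Z$ be the finite set of centers on $X$ of lc places of $(X',\Delta')$ that are not contained in $W$. If $Z'\in\mathcal Z$, then each component of $f^{-1}(Z')$ is the center of a preimage of an lc place. By \eqref{E-b} it belongs to $\mathcal Z$. So $f$ maps a subset of $\mathcal Z$, consisting of all these components, onto $\mathcal Z$. It follows that $f$ permutes $\mathcal Z$ and that each $f^{-1}(Z')$ is irreducible.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L-kollar}]
We may assume that $Z'$ is totally invariant. Let $\eta$ be its generic point, and keep $T$, $b$ and $m$ from the previous proof. On $\Spec\cO$ take general elements $g_1,\dots,g_l$ of $\fa_m$, with $l$ large, and put
\[
\Gamma=\frac{a(E)}{ml}\sum_{i=1}^l\operatorname{div}(g_i).
\]
By Bertini's theorem, $\Delta+\Gamma$ is an lc boundary. Its lc places are exactly the quasi-monomial valuations with $b(v)=0$, and on them $v(\Gamma)=T(v)$. By assumption one of them is centered at $\eta$.

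We first show that, for small rational $\ep>0$, every Koll\'ar component $S$ over $\eta$ of the klt boundary $\Delta_\ep=\Delta+(1-\ep)\Gamma$ is an lc place of $\Delta+\Gamma$. Let $\mu:Y\to\Spec\cO$ extract $S$, and denote strict transforms by a subscript $Y$. Then
\[
\lct(Y,\Delta_Y+S;\Gamma_Y)\geq1-\ep .
\]
Log canonical thresholds with fixed dimension and fixed finite sets of coefficients satisfy the ascending chain condition \cite{HMX}. So if $\ep$ is small, independently of $S$, the pair $(Y,\Delta_Y+S+\Gamma_Y)$ is lc. Write
\[
K_Y+\Delta_Y+S+\Gamma_Y=\mu^*(K_X+\Delta+\Gamma)+\gamma S,\qquad\gamma\geq0 .
\]
If $\gamma>0$, then $-\gamma S$ is $\mu$-ample. We can add a general effective $G_Y\sim_\Q-\gamma S$ and keep the pair lc. Then $G=\mu_*G_Y$ is $\Q$-Cartier and passes through $\eta$, and $\Delta+\Gamma+G$ is lc. This is impossible, since $\Delta+\Gamma$ has an lc place centered at $\eta$. Hence $\gamma=0$.

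Let $v_\alpha$ be the minimizer given by Proposition \ref{P-known}(e) for $\Delta_\ep$. The nearby rational $v_\beta$ are multiples of Koll\'ar components, so they are lc places of $\Delta+\Gamma$. By continuity $b(v_\alpha)=0$.

Choose $u$ with $f_*u=qv_\alpha$. By \eqref{E-b} and \eqref{E-T} we have $b(u)=0$ and $T(u)=T(v_\alpha)$. So $u$ and $v_\alpha$ have the same log discrepancy $\ep T(v_\alpha)$ for $\Delta_\ep$. Also $\vol(u)\leq\vol(v_\alpha)$ by Lemma \ref{L-pull}(1). Uniqueness of the minimizer gives $u=v_\alpha$.

By Lemma \ref{L-rational}, $f_*v_\beta=qv_\beta$ for rational $\beta$ near $\alpha$. The corresponding divisor is a Koll\'ar component for $\Delta_\ep$, and therefore for $\Delta$.
\end{proof}

\section{Polarized endomorphisms and log Calabi--Yau pairs}

We now state the conjecture in full.

\begin{conj}[Gongyo]\label{C-gongyo}
Let $f$ be a $q$-polarized endomorphism of a smooth projective variety $X$. Then for some $s\geq1$ the pair $(X,R_{f^s}/(q^s-1))$ is lc, and
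\[
K_X+\frac{R_{f^s}}{q^s-1}\sim_\Q0 .
\]
\end{conj}

The second assertion says that $f^{s*}K_X\sim_\Q q^sK_X$. This is clear on $\PP^n$. In general it follows from log canonicity by the cone theorem.

\begin{thm}\label{T-CY}
Let $(X,\Delta,f)$ be admissible, with $(X,\Delta)$ klt. Then for all sufficiently divisible $s$ the pair $(X,B_s)$ is lc and $K_X+B_s\sim_\Q0$. In particular Conjecture \ref{C-gongyo} holds, and it holds for all projective varieties with klt singularities.
\end{thm}

\begin{proof}
By Meng--Zhang \cite[Theorem 1.1 and Section 4]{MZ}, a projective variety with a polarized endomorphism has only finitely many contractible extremal rays, and an iterate of $f$ fixes each of them. Take $s$ so divisible that $f^s$ fixes these rays and that Theorem \ref{T-main} applies. With $D=K_X+\Delta$ we have
\begin{equation}\label{E-class}
K_X+B_s\sim_\Q\frac{q^sD-f^{s*}D}{q^s-1}.
\end{equation}

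If a curve $C$ spans a contractible extremal ray, then $f^s_*C$ is numerically a multiple of $C$. Intersecting with $H$ shows that the factor is $q^s$. By \eqref{E-class}, $(K_X+B_s)\cdot C=0$. The cone and contraction theorems for lc pairs \cite{Fu} say that a log canonical divisor which is not nef is negative on some contractible extremal ray. Hence $K_X+B_s$ is nef.

Since $f^{s*}D\cdot H^{n-1}=q^sD\cdot H^{n-1}$, we also have $(K_X+B_s)\cdot H^{n-1}=0$. Thus $K_X+B_s$ is numerically trivial. For a projective lc pair this implies $K_X+B_s\sim_\Q0$, by \cite{Go}.
\end{proof}

For projective space the result is a statement about polynomials.

\begin{cor}
Let $F:\C^{n+1}\to\C^{n+1}$ be homogeneous of degree $q\geq2$, with $F^{-1}(0)=\{0\}$. For all sufficiently divisible $s$, the Jacobian determinant of the iterate $F^s$ has log canonical threshold exactly $1/(q^s-1)$ at the origin. In particular, its multiplicity along any subvariety of codimension $k$ is at most $k(q^s-1)$.
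\end{cor}

\begin{proof}
The Jacobian defines the cone over $R_{f^s}$, where $f$ is the induced endomorphism of $\PP^n$. The divisor $R_{f^s}/(q^s-1)$ has degree $n+1$ and is lc by Theorem \ref{T-main}. So its cone is lc, and the blow-up of the origin gives an lc place. The bound on multiplicities is log canonicity tested on the blow-up of the subvariety.
\end{proof}

\begin{rmk}
We make no claim for lc varieties that are not klt. For these, $(P_n)$ reduces the log canonicity of $(X,B_s)$ to a neighborhood of the non-klt locus, which is totally invariant under an iterate of $f$ by \cite{BH}.
\end{rmk}

\end{document}
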